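# The Highest Waves of the Focusing Nonlinear Schrödinger Equation and the Degenerate Third Painlevé Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a sharp bound for the amplitude of an arbitrary solution of the focusing nonlinear Schrödinger equation in terms of its conserved scattering data. For small dispersion $\varepsilon$ we show that a wave of mass $M$ is never higher than $(1+o(1))M/(2\varepsilon)$. Every wave that reaches this height is described by Suleimanov's special solution, whose axial values are given by the odd meromorphic solution of dP3. A fixed bell-shaped Cauchy datum reaches this height if and only if it is even.

*Mathematics Subject Classification:* 35Q55; 34M55; 37K15; 35B25

**Contents**

1. Introduction
2. Expansion as $\lambda\to i\infty$
3. Amplitude bound
4. Limiting profiles
5. Asymptotics as $\varepsilon\to0$
6. Eigenvalues for bell-shaped data
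7. Maximal focusing of bell-shaped data
8. The function $\Psi(0,T)$

## 1 Introduction

For $a=i/2$ and $b\neq0$ the degenerate third Painlevé equation (dP3)
$$u''=\frac{(u')^2}{u}-\frac{u'}{\tau}+\frac1\tau\big(-8u^2+2ab\big)+\frac{b^2}{u}\tag{1.1}$$
has exactly one odd meromorphic solution with $u(0)=0$. This was proved by Kitaev [10, Theorem 2.7], who also found its monodromy data and its asymptotics for large $\tau$. The value $a=i/2$ comes from the focusing nonlinear Schrödinger equation with small dispersion,
$$i\varepsilon\psi_t+\tfrac12\varepsilon^2\psi_{xx}+|\psi|^2\psi=0.\tag{1.2}$$
Throughout the paper $s\in(1/2,1]$ is fixed, and a *solution* belongs to $C(\mathbb R;H^s(\mathbb R))$. Its *mass* is the conserved quantity $M=\int|\psi|^2dx$. We mostly work with the normalized equation
$$iq_T+\tfrac12q_{XX}+|q|^2q=0.\tag{1.3}$$
For any $\ell>0$ the formula
$$q(X,T)=\frac\ell\varepsilon\,\psi\Big(x_0+\ell X,\ t_0+\frac{\ell^2}{\varepsilon}T\Big)\tag{1.4}$$
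turns a solution of (1.2) into a solution of (1.3) of mass $\ell M/\varepsilon^2$.

Talanov [16] found solutions of the dispersionless limit of (1.2) in which the whole mass collapses to a point. Suleimanov [15] argued by formal asymptotics that, when dispersion arrests the collapse, the wave is described by a universal solution $\Psi(X,T)$ of (1.3). On the axis, $|\Psi(0,\tau^2)|=|u(\tau)/\tau|$, where $u$ is the above solution of (1.1) with $b=4$. In [10] Kitaev asked for a fuller explanation of this role of the Painlevé function. He also pointed out that the same $\Psi$ had turned up in an unrelated problem, as the rogue wave of infinite order of Bilman, Ling and Miller [3].

Since then $\Psi$ has been obtained as a limit of several other families:

- multiple-pole solitons and related solutions [2, 4];
- reflectionless "soliton ensembles" which replace Talanov's data, by Buckingham, Jenkins and Miller [6];
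- multisolitons of maximal amplitude with random eigenvalues, by Gkogkou, Mazzuca and McLaughlin [9].

The last two papers are the closest to ours. In all these works the solutions are built from exactly prescribed scattering data. Such results do not extend by perturbation to other Cauchy data, because the modulational instability of (1.2) has growth rate of order $1/\varepsilon$. They leave open which property of a wave forces it to look like $\Psi$, and whether a datum such as a Gaussian ever produces $\Psi$. This paper answers both questions.

In Sections 2 and 3 we bound the amplitude of every solution of (1.3) by a conserved quantity. For generic rapidly decreasing data, with eigenvalues $\lambda_j$ and reflection coefficient $r$, the bound reads
$$|q(X,T)|\le2\sum_j\operatorname{Im}\lambda_j+\frac1\pi\int_{\mathbb R}\operatorname{arsinh}|r(\lambda)|\,d\lambda,\tag{1.5}$$
and it is sharp (Theorem 3.2 and Proposition 3.3). The case $r=0$ is the familiar bound for multisolitons. Its finite-gap analogue is due to Bertola and Tovbis [1] and to Wright [18].

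Sections 4 and 5 contain the main result, Theorem 5.1. It applies to all data with $\|\psi(\cdot,0)\|_{H^s}=o(\varepsilon^{-2s})$, in particular to $A(x)e^{iS(x)/\varepsilon}$ with $A\in H^s$ and real Lipschitz $S$. No analyticity and no information about the spectrum is assumed. We prove that
$$\sup_{x,t\in\mathbb R}|\psi(x,t)|\le(1+o(1))\frac{M}{2\varepsilon},\tag{1.6}$$
and that near *any* point where this height is asymptotically reached, the rescaled solution converges to $\Psi$. Thus Suleimanov's solution is the shape of the highest possible wave. We also find all other limiting profiles (Theorem 4.2), and these show that universality fails at every lower height. The scheme of a sharp inequality, its case of equality, and compactness is modelled on Weinstein's treatment of critical collapse [17]. Our inequality, however, comes from function theory in the spectral half-plane.

In Sections 6 and 7 we take a fixed bell-shaped datum $\psi(x,0)=A(x)$. If $A$ is even, then for all but countably many $\varepsilon$ the exact solution returns again and again to the height (1.6), and so displays $\Psi$. This covers the Gaussian, $\operatorname{sech}x$, and Talanov's semicircle. If $A$ is not even, the height is not reached (Theorem 7.2). The focusing times come from Kronecker's theorem, and we do not estimate them, except for $A=\operatorname{sech}x$, where an explicit one is given. In particular, we make no claim about the collapse time of the dispersionless solution.

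In Section 8 we return to equation (1.1). We derive its relation with $\Psi$ in our normalization, and obtain the case $a=\pm i/2$ of Conjecture 9.4 of [10].

## 2 Expansion as $\lambda\to i\infty$

Equation (1.3) is globally well posed in $L^2$ and in $H^s$, and it preserves the Schwartz class [7]. Koch and Tataru [12, Corollary 1.2] proved that
$$\|q(\cdot,0)\|_{H^s}\le K\quad\Longrightarrow\quad\sup_T\|q(\cdot,T)\|_{H^s}\le C\big(K+K^{1+2s}\big).\tag{2.1}$$
Let $\sigma_1,\sigma_3$ be the Pauli matrices, let $\mathbb C_+$ be the upper half-plane, and put $\theta=\lambda X+\lambda^2T$. Matrix norms are operator norms. The Lax pair of (1.3) is [19]
$$\Phi_X=(-i\lambda\sigma_3+Q)\Phi,\qquad\Phi_T=V\Phi,\tag{2.2}$$
$$Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},\qquad V=-i\lambda^2\sigma_3+\lambda Q+\frac i2\begin{pmatrix}|q|^2&q_X\\ \bar q_X&-|q|^2\end{pmatrix}.$$

In this section and the next, $M$ is the mass of $q$. For $q\in L^2$ and $\lambda\in\mathbb C_+$ define the column $m^-$ by
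$$m_1^-(X)=1+\int_{-\infty}^Xq\,m_2^-\,dY,\qquad m_2^-(X)=-\int_{-\infty}^Xe^{2i\lambda(X-Y)}\bar q(Y)m_1^-(Y)\,dY.$$
Elimination of $m_2^-$ gives a Volterra equation whose kernel is majorized by $|q(Y)|\int_Y^\infty|q(Z)|e^{-2(Z-Y)\operatorname{Im}\lambda}dZ$. The integral of this majorant is at most $M/(2\operatorname{Im}\lambda)$. Hence the Neumann series converges, and $m^-$ is holomorphic in $\lambda$ and continuous in $q\in L^2$, uniformly in $X$. Put
$$m^+(X)=\sigma_1\tilde m^-(-X),\tag{2.3}$$
where $\tilde m^-$ corresponds to the potential $\bar q(-X)$.

We call $J=(m^-,m^+)$ the *Jost matrix*. The matrix $Je^{-i\lambda X\sigma_3}$ solves the first equation (2.2). Therefore
$$\alpha(\lambda)=\det J=m_1^-(+\infty)$$
does not depend on $X$. It is the reciprocal of the transmission coefficient.

Since $\partial_X|m^-|^2=-4|m_2^-|^2\operatorname{Im}\lambda$, we have $|m^\pm|\le1$ and $|\alpha|\le1$. The singular values of $J$ satisfy $s_1^2+s_2^2\le2$ and $s_1s_2=|\alpha|$. So $s_1^2(2-s_1^2)\ge|\alpha|^2$, which gives
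$$\|J\|^2\le1+\sqrt{1-|\alpha|^2}\le2,\qquad\lambda\in\mathbb C_+.\tag{2.4}$$
Define the Hermitian matrix
$$H(X)=\begin{pmatrix}M_-(X)&q(X)\\ \bar q(X)&M_+(X)\end{pmatrix},\qquad M_-(X)=\int_{-\infty}^X|q|^2dY,\qquad M_+=M-M_-.$$

**Lemma 2.1.** *Let $q\in H^s$. For $\kappa>\|q\|_\infty$ we have $\alpha(i\kappa)\ne0$ and, for a suitable value of the logarithm,*
$$|2\kappa\ln\alpha(i\kappa)+M|\le\kappa^{-s}M^{1/2}\|q\|_{\dot H^s}+\kappa^{-2}M\|q\|_\infty^2.\tag{2.5}$$
*Moreover, uniformly for $X\in\mathbb R$ and for $q$ in bounded subsets of $H^s$,*
$$J(X,i\kappa)=I-\frac{H(X)}{2\kappa}+O\big(\kappa^{-1/2-s}\big),\qquad\kappa\to+\infty.\tag{2.6}$$

*Proof.* At $\lambda=i\kappa$ the ratio $\rho=m_2^-/m_1^-$ vanishes at $-\infty$ and solves $\rho'=-2\kappa\rho-\bar q-q\rho^2$. Where $|\rho|=1$ we would have $(|\rho|^2)'\le-4\kappa+4|q|<0$. Hence $|\rho|<1$ on the whole line.

Let $K(X)=2\kappa e^{-2\kappa X}$ for $X>0$ and $K(X)=0$ for $X<0$. Then $2\kappa\rho=-K*(\bar q+q\rho^2)$, so that $\|\rho\|_\infty\le\|q\|_\infty/\kappa$. We estimate $\bar q-K*\bar q$ by Plancherel's theorem and by the Hölder continuity of $q$, and obtain
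$$\|2\kappa\rho+\bar q\|_2\le\kappa^{-s}\|q\|_{\dot H^s}+\kappa^{-2}\|q\|_2\|q\|_\infty^2,$$
$$\|2\kappa\rho+\bar q\|_\infty\le C\kappa^{1/2-s}\|q\|_{\dot H^s}+\kappa^{-2}\|q\|_\infty^3.$$
Since $m_1^-=\exp\int_{-\infty}^Xq\rho\,dY$ and $m_2^-=\rho m_1^-$, this gives (2.5) and the first column of (2.6). The second column follows from (2.3). ∎

**Lemma 2.2.** *Let $q$ be a solution of (1.3). Then $\alpha$ does not depend on $T$, and for each $(X,T)$ there is an entire matrix function $U$ with $\det U=1$ such that*
$$J(X,T,\lambda)=U(\lambda)J(0,0,\lambda)e^{i\theta\sigma_3},\qquad\lambda\in\mathbb C_+.\tag{2.7}$$
*For every $\kappa>0$, with a constant depending only on $\kappa$,*
$$\ln\|U(\lambda)\|\le C_\kappa\big(1+|X|+|T|-\ln|\alpha(i\kappa)|\big),\qquad|\lambda|\le\kappa/4.\tag{2.8}$$

*Proof.* Suppose first that $q$ is a Schwartz solution. Then $Je^{-i\theta\sigma_3}$ solves both equations (2.2), see [8]. So (2.7) holds, $U$ being the fundamental solution of (2.2) equal to $I$ at $(0,0)$. This $U$ is entire, $\det U=1$, and $U(\bar\lambda)^*=U(\lambda)^{-1}$. In particular, $\|U(\bar\lambda)\|=\|U(\lambda)\|$.

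By (2.4) and (2.7), $\|U\|\le2e^{|\operatorname{Im}\theta|}/|\alpha|$ in $\mathbb C_+$. For $0<\eta\le\kappa/2$ the Poisson–Jensen inequality gives
$$\frac1\pi\int_{\mathbb R}\frac{(\kappa-\eta)\big(-\ln|\alpha(\xi+i\eta)|\big)}{\xi^2+(\kappa-\eta)^2}\,d\xi\le-\ln|\alpha(i\kappa)|,$$
with a nonnegative integrand. Integrating in $\eta$, we bound the area integral of $\ln\|U\|\ge0$ over $|\lambda|\le\kappa/2$. As $\ln\|U\|$ is subharmonic, (2.8) follows.

In the general case, approximate $q(\cdot,0)$ in $L^2$ by Schwartz functions. The Jost matrices converge for each $(X,T)$. By (2.8), applied with large $\kappa$, the matrices $U$ form a normal family. Any limit has the required properties. ∎

## 3 Amplitude bound

By (2.6), the value $q(X,T)$ is an entry of the derivative at infinity of a bounded holomorphic matrix. Such derivatives obey the following form of Julia's lemma.

**Lemma 3.1.** *Let $f$ be bounded and holomorphic in $\mathbb C_+$, with zeros at distinct points $\lambda_1,\dots,\lambda_N$, $N\ge0$. Suppose that $|f|^2\le W$ a.e. on $\mathbb R$, where $\ln W\in L^1$, and that $f(i\kappa)=1-h/(2\kappa)+o(1/\kappa)$ with real $h$. Then*
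$$h\ge4\sum_j\operatorname{Im}\lambda_j-\frac1\pi\int_{\mathbb R}\ln W\,d\lambda.$$

*Proof.* Multiply the inequality
$$\ln|f(i\kappa)|\le\sum_j\ln\left|\frac{i\kappa-\lambda_j}{i\kappa-\bar\lambda_j}\right|+\frac1{2\pi}\int_{\mathbb R}\frac{\kappa\ln W(\lambda)}{\lambda^2+\kappa^2}\,d\lambda$$
by $2\kappa$ and let $\kappa\to\infty$. ∎

Using the boundary values of $\alpha$ on $\mathbb R$, define the conserved quantities
$$\beta(\lambda)=\sqrt{1-|\alpha(\lambda)|^2},\qquad B=\frac1\pi\int_{\mathbb R}\ln(1+\beta)\,d\lambda.$$

**Theorem 3.2.** *Every solution of (1.3) satisfies, at every point $(X,T)$,*
$$|q|\le\sqrt{(M_-+B)(M_++B)}\le\frac M2+B.\tag{3.1}$$

*Proof.* We may assume that $B<\infty$. For a unit vector $e$, apply Lemma 3.1 to $f=e^*Je$. By (2.4) we can take $W=1+\beta$, and by (2.6) we have $h=e^*He$. Hence the matrix $H+BI$ is nonnegative, and so is its determinant. ∎

From now on
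$$v=\tfrac1{\sqrt2}(1,1)^{\mathrm T},\qquad w=\tfrac1{\sqrt2}(1,-1)^{\mathrm T}.$$

**Proposition 3.3.** *Let $q$ be a Schwartz solution for which $\alpha$ has finitely many zeros $\lambda_j$, all simple and none real. Then $M/2+B$ equals the right-hand side of (1.5). For every finite set $\{\lambda_j\}\subset\mathbb C_+$ and every nonnegative Schwartz function $|r|$, there is a solution with these data for which (1.5) is an equality at $(0,0)$.*

*Proof.* We have $|r|=\beta/\sqrt{1-\beta^2}$, so $\operatorname{arsinh}|r|=\frac12\ln\frac{1+\beta}{1-\beta}$. The first claim follows from the trace formula [8]
$$M=4\sum_j\operatorname{Im}\lambda_j-\frac1\pi\int_{\mathbb R}\ln(1-\beta^2)\,d\lambda.$$

For real $\lambda$ the columns of $J(0,0,\lambda)$ are unit vectors, and their scalar product is the second scattering coefficient. By inverse scattering theory [8, Part I, Chapter II], this coefficient can be any Schwartz function of modulus less than 1. The eigenvalues and the nonzero norming constants can be prescribed independently of it. Choose the coefficient to be $-\beta$, and choose the norming constants so that $J(0,0,\lambda_j)v=0$.

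Then $|Jv|^2=1-\beta$ on $\mathbb R$. Lemma 3.1 for $f=v^*Jv$ gives
$$\frac M2+\operatorname{Re}q(0,0)=v^*Hv\ge4\sum_j\operatorname{Im}\lambda_j-\frac1\pi\int_{\mathbb R}\ln(1-\beta)\,d\lambda=M+B.\qquad∎$$

## 4 Limiting profiles

We call a sequence $q_n$ of solutions of (1.3) *semiclassical* if each $q_n$ has mass 8 and $\|q_n(\cdot,T_n^0)\|_{\dot H^s}\to0$ for some times $T_n^0$. In this section we find all limits of such sequences.

Let $\mathcal I$ be the set of $2\times2$ matrix functions $\Theta$, holomorphic in $\mathbb C\setminus\{0\}$ and at $\infty$, such that
$$\Theta(\infty)=I,\qquad\det\Theta=e^{-4i/\lambda},\qquad\|\Theta\|\le1\ \text{ in }\mathbb C_+.$$
Each $\Theta\in\mathcal I$ is unitary on $\mathbb R\setminus\{0\}$. We write $\Theta=I+H[\Theta]/(2i\lambda)+O(\lambda^{-2})$.

**Lemma 4.1.** *Let $q_n$ be semiclassical and let $(X_n,T_n)$ be arbitrary points. Then $\alpha_n\to e^{-4i/\lambda}$ in $\mathbb C_+$. Along a subsequence, $J_n(X_n,T_n,\cdot)$ converges locally uniformly in $\mathbb C_+$ to some $\Theta\in\mathcal I$, and $q_n(X_n,T_n)\to H[\Theta]_{12}$.*

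*Proof.* By interpolation, $\|q_n(\cdot,T_n^0)\|_\infty\to0$. Estimate (2.5) at time $T_n^0$ shows that $\alpha_n(i\kappa)\to e^{-4/\kappa}$ for all $\kappa>0$. Vitali's theorem gives the first claim.

By (2.1) the $q_n$ are bounded in $H^s$, uniformly in $n$ and $T$. We can therefore pass to a subsequence along which $H_n(X_n,T_n)\to H$ and, by Montel's theorem, $J_n(X_n,T_n,\cdot)\to\Theta$. From (2.4),
$$\|\Theta\|^2\le1+\sqrt{1-|e^{-4i/\lambda}|^2}.$$
The right-hand side is bounded, and it tends to 1 at every boundary point of $\mathbb C_+$ except 0. By the maximum principle for bounded functions, $\|\Theta\|\le1$.

The boundary values of $\Theta$ are contractions with unimodular determinant, so they are unitary. In the lower half-plane put $\Theta(\lambda)=(\Theta(\bar\lambda)^*)^{-1}$. This function is bounded by $e^{4/|\lambda|}$ and has the same boundary values a.e. By Morera's theorem $\Theta$ is holomorphic in $\mathbb C\setminus\{0\}$, and the singularity at $\infty$ is removable. Finally, (2.6) is uniform in $n$, so $\Theta(\infty)=I$ and $H[\Theta]=H$. ∎

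Given $\Theta\in\mathcal I$ and $(X,T)$, consider the problem of finding an entire matrix $U$ with $\det U=1$ such that
$$U(\lambda)\Theta(\lambda)e^{i\theta\sigma_3}\to I,\qquad\lambda\to\infty.\tag{4.1}$$
By Liouville's theorem it has at most one solution. When the solution exists, we put
$$\Psi_\Theta(X,T)=2i\lim_{\lambda\to\infty}\lambda\big(U\Theta e^{i\theta\sigma_3}\big)_{12}.$$

**Theorem 4.2.** (i) *Let $q_n$ be semiclassical and $J_n(0,0,\cdot)\to\Theta$. Then problem (4.1) is solvable for all $(X,T)$, we have $U\Theta e^{i\theta\sigma_3}\in\mathcal I$, and $q_n\to\Psi_\Theta$ locally uniformly on $\mathbb R^2$.*

(ii) *Every $\Theta\in\mathcal I$ arises in this way.*

*Thus the locally uniform limits of semiclassical sequences are exactly the functions $\Psi_\Theta$, $\Theta\in\mathcal I$.*

*Proof.* (i) Let $(X_n,T_n)\to(X,T)$, and let $U_n$ be the corresponding matrices in (2.7). By (2.8) and Lemma 4.1, every subsequence has a further subsequence along which
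$$U_n\to U,\qquad J_n(X_n,T_n,\cdot)\to\tilde\Theta\in\mathcal I,\qquad q_n(X_n,T_n)\to H[\tilde\Theta]_{12}.$$
Here $U$ is entire and $\det U=1$. The identity $\tilde\Theta=U\Theta e^{i\theta\sigma_3}$ holds in $\mathbb C_+$, hence in $\mathbb C\setminus\{0\}$. So $U$ solves (4.1), and $H[\tilde\Theta]_{12}=\Psi_\Theta(X,T)$. Thus $q_n(X_n,T_n)\to\Psi_\Theta(X,T)$ whenever $(X_n,T_n)\to(X,T)$, which implies locally uniform convergence.

(ii) We use Potapov's theorem [13]. It states that an entire matrix function of $z$ which is contractive in $\mathbb C_+$, unitary on $\mathbb R$, and equal to $I$ at $0$, is the value at some $y=L$ of the solution of
$$F_y=izF\mathcal H(y),\qquad F|_{y=0}=I,$$
with a measurable $\mathcal H\ge0$ of trace 1. Apply it to $\Theta$ with $z=-1/(2\lambda)$. The determinant shows that $L=8$.

Each $\mathcal H(y)$ is a convex combination of orthogonal projections of rank one. Hence $\mathcal H$ is a weak-$*$ limit of step functions with $N$ equal steps whose values $P_1,\dots,P_N$ are such projections. The corresponding solutions converge, so
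$$\prod_{k=1}^N\big(I-P_k+e^{-4i/(N\lambda)}P_k\big)\to\Theta.$$
In the $k$-th factor replace the exponential by $(\lambda-\lambda_k)/(\lambda-\bar\lambda_k)$, where $\lambda_k=k/N^2+2i/N$. On compact subsets of $\mathbb C_+$ this changes each factor by $O(N^{-2})$, and all factors are contractions. So the new products $\chi_N$ also tend to $\Theta$.

Conjugating $\chi_N$ by constant unitary matrices tending to $I$, we arrange that no kernel $\ker\chi_N(\lambda_k)$ is a coordinate axis. There is then an $N$-soliton solution $q_N$ with eigenvalues $\lambda_k$ whose matrix $J_N(0,0,\cdot)$ has the same kernels. The rational matrix $J_N\chi_N^{-1}$ has no poles in $\mathbb C_+$, has determinant 1, is unitary on $\mathbb R$, and equals $I$ at $\infty$. By reflection it has no poles at all, so $J_N(0,0,\cdot)=\chi_N$.

The mass of $q_N$ is $4\sum\operatorname{Im}\lambda_k=8$. The velocities are distinct, so as $T\to\infty$ the solution splits in $H^1$ into single solitons [8, 19]. Therefore
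$$\lim_{T\to\infty}\|\partial_Xq_N\|_2^2\le16\sum_k|\lambda_k|^2\operatorname{Im}\lambda_k=O(N^{-2}),$$
and the sequence $q_N$ is semiclassical. ∎

One element of $\mathcal I$ is extremal:
$$\Theta_*=ww^*+e^{-4i/\lambda}vv^*=e^{-2i/\lambda}e^{-2i\sigma_1/\lambda}.$$

**Lemma 4.3.** *For $\Theta\in\mathcal I$ we have $|H[\Theta]_{12}|\le4$. If $H[\Theta]_{12}=4$, then $\Theta=\Theta_*$.*

*Proof.* The matrix $H[\Theta]$ is Hermitian by unitarity, nonnegative by contractivity, and has trace 8. So $|H[\Theta]_{12}|\le4$, and $H[\Theta]_{12}=4$ forces $H[\Theta]=8vv^*$.

In that case $f=w^*\Theta w=1+O(\lambda^{-2})$. If $f\not\equiv1$, then $f=1+c\lambda^{-n}+\cdots$ with $c\ne0$ and $n\ge2$. This makes $|f|>1$ far out on some ray in $\mathbb C_+$, which is impossible. Hence $f\equiv1$. As $\Theta$ is a contraction, $\Theta w=\Theta^*w=w$, and then $\Theta v=(\det\Theta)v$. ∎

We recall the definition of the solution of Suleimanov and of Bilman, Ling and Miller, in the form given in [5, Sections 1.1 and 1.2]. Let $G=\frac1{\sqrt2}\left(\begin{smallmatrix}1&1\\-1&1\end{smallmatrix}\right)$. There is a unique matrix $\mathbf P$, holomorphic for $|\lambda|\ne1$ and tending to $I$ at $\infty$, whose boundary values on the unit circle are continuous and satisfy
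$$\mathbf P_{\rm out}=\mathbf P_{\rm in}\,e^{-i(\theta+2/\lambda)\sigma_3}Ge^{i(\theta+2/\lambda)\sigma_3}.\tag{4.2}$$
One sets $\Psi=2i\lim_{\lambda\to\infty}\lambda\mathbf P_{12}$. It is proved in [5] that $\Psi$ is real analytic, solves (1.3), is even in $X$, and satisfies
$$\int_{\mathbb R}|\Psi(X,T)|^2dX=8\quad\text{for all }T.\tag{4.3}$$

**Lemma 4.4.** $\Psi_{\Theta_*}=\Psi$.

*Proof.* Let $U$ solve (4.1) for $\Theta_*$. Put
$$\mathbf P=U\Theta_*e^{i\theta\sigma_3}\operatorname{diag}\big(e^{4i/\lambda},1\big)\ \text{ for }|\lambda|>1,\qquad\mathbf P=UG^{-1}e^{i\theta\sigma_3}\ \text{ for }|\lambda|<1.$$
Since $G^{-1}\sigma_3G=\sigma_1$, this matrix satisfies (4.2). It tends to $I$ at $\infty$, and there its second column is that of $U\Theta_*e^{i\theta\sigma_3}$. ∎

## 5 Asymptotics as $\varepsilon\to0$

We now return to equation (1.2) and collect the results of Section 4. The parameter $\varepsilon$ tends to zero along an arbitrary set.

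**Theorem 5.1.** *Let $\psi^\varepsilon$ be solutions of (1.2) whose masses $M=M(\varepsilon)$ stay between two positive constants, and suppose that*
$$\|\psi^\varepsilon(\cdot,0)\|_{H^s}=o\big(\varepsilon^{-2s}\big).\tag{5.1}$$
*Then*
$$\limsup_{\varepsilon\to0}\ \frac{2\varepsilon}{M}\sup_{x,t\in\mathbb R}|\psi^\varepsilon(x,t)|\le1.\tag{5.2}$$
*Let $(x_\varepsilon,t_\varepsilon)$ be any points at which $2\varepsilon M^{-1}|\psi^\varepsilon|\to1$, and let $\gamma_\varepsilon=\arg\psi^\varepsilon(x_\varepsilon,t_\varepsilon)$. Then*
$$e^{-i\gamma_\varepsilon}\,\frac{8\varepsilon}{M}\,\psi^\varepsilon\Big(x_\varepsilon+\frac{8\varepsilon^2}{M}X,\ t_\varepsilon+\frac{64\varepsilon^3}{M^2}T\Big)\longrightarrow\Psi(X,T)\tag{5.3}$$
*in $L^2(\mathbb R)\cap L^\infty(\mathbb R)$ with respect to $X$, uniformly for bounded $T$.*

*Proof.* Take any sequence $\varepsilon_n\to0$ and any points $(x_n,t_n)$. Define $q_n$ by (1.4), centred at $(x_n,t_n)$, with $\ell=8\varepsilon_n^2/M$, and multiply it by a phase so that $q_n(0,0)\ge0$. The mass of $q_n$ is 8. At the time corresponding to $t=0$,
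$$\|q_n\|_{\dot H^s}=\sqrt{8/M}\,\ell^s\|\psi^{\varepsilon_n}(\cdot,0)\|_{\dot H^s}\to0.$$
So the sequence is semiclassical. Lemmas 4.1 and 4.3 give $\limsup q_n(0,0)\le4$, which is (5.2).

Suppose that $q_n(0,0)\to4$. By the same lemmas, the only limit point of $J_n(0,0,\cdot)$ is $\Theta_*$, so
$$J_n(0,0,\cdot)\to\Theta_*.\tag{5.4}$$
By Theorem 4.2 and Lemma 4.4, $q_n\to\Psi$ locally uniformly.

Let $T_n\to T$. Both $q_n(\cdot,T_n)$ and $\Psi(\cdot,T_n)$ converge pointwise to $\Psi(\cdot,T)$. By (4.3) all these functions have the same $L^2$ norm, so both sequences converge in $L^2$. This gives convergence in $L^2$, uniformly for bounded $T$. By (2.1) the $q_n$, and hence also $\Psi$, are bounded in $H^s$. Convergence in $L^\infty$ follows by interpolation. ∎

**Remark 5.2.** For $A\in H^s$ and real Lipschitz $S$, interpolation between $L^2$ and $H^1$ gives $\|Ae^{iS/\varepsilon}\|_{H^s}=O(\varepsilon^{-s})$. So (5.1) holds for such data with a wide margin. One cannot replace $o$ by $O$ in (5.1): a single soliton of mass $M$ has height exactly $M/(2\varepsilon)$, and its $H^s$ norm is of order $\varepsilon^{-2s}$.

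**Remark 5.3.** No lower height implies universality. Let $P$ be an orthogonal projection of rank one with $0<|P_{12}|<1/2$, and let $\Theta=e^{-4iP/\lambda}$. By Theorem 4.2 the profile $\Psi_\Theta$ occurs as a limit. Its height at the origin, $8|P_{12}|$, can be arbitrarily close to 4. As in Lemma 4.4, it is one of the general rogue waves of [5], all of which have mass 8.

However, $|\Psi_\Theta|$ never equals 4, so $\Psi_\Theta$ is not a translated or rescaled copy of $\Psi$. Otherwise Lemma 4.3, after a change of phase, would give $U=e^{-4iP'/\lambda}e^{-i\theta\sigma_3}e^{4iP/\lambda}$ with a projection $P'$ such that $|P'_{12}|=1/2$. Since $(I-P')P\ne0$, this matrix is unbounded as $\lambda\to i0$, whereas $U$ is entire.

## 6 Eigenvalues for bell-shaped data

We call a function $A\ge0$ in $H^s$ *bell-shaped* if:

- the set $\{A>0\}$ is an interval containing 0;
- on this interval $A$ is $C^1$ and $xA'(x)<0$ for $x\ne0$;
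- $A^2(x)=A_0^2-\omega^2x^2+o(x^2)$ as $x\to0$, where $A_0,\omega>0$.

Examples are $e^{-x^2}$, $\operatorname{sech}x$, and Talanov's datum $\sqrt{(1-x^2)_+}$, which lies in $H^s$ for $s<1$. For $0<k<A_0$, let $x_-(k)<0<x_+(k)$ be the roots of $A=k$. From now on $M=\int A^2dx$.

With $\ell=1$ and $g=1/\varepsilon$, formula (1.4) turns the datum $\psi(x,0)=A(x)$ into $q(X,0)=gA(X)$. For this potential and $\lambda=i\kappa=ikg$, introduce Prüfer variables on $X\le0$ by
$$m^-=e^{-\kappa X}R^{1/2}(\cos\phi,\,-\sin\phi)^{\mathrm T},\qquad\phi(-\infty)=0,$$
and put $\mathcal E=R(A-k\sin2\phi)$. Then
$$\phi'=g(A-k\sin2\phi),\qquad R'=2\kappa R\cos2\phi,\qquad\mathcal E'=A'R.\tag{6.1}$$
Since $R\le e^{2\kappa X}$, we have $\mathcal E(-\infty)=0$, and so $\mathcal E\ge0$. Thus $\phi$ is nondecreasing, and
$$0\le\phi<\pi/4,\qquad\sin2\phi\le A/k\qquad\text{wherever }A<k.\tag{6.2}$$

Let $\phi_-,R_-$ be the values of $\phi,R$ at $X=0$. Let $\phi_+,R_+$ be the same quantities for the datum $A(-x)$. By (2.3),
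$$J(0,0,i\kappa)=\begin{pmatrix}\cos\phi_-&-\sin\phi_+\\-\sin\phi_-&\cos\phi_+\end{pmatrix}\begin{pmatrix}R_-^{1/2}&0\\0&R_+^{1/2}\end{pmatrix}.\tag{6.3}$$
The monotonicity in the next lemma is a form of the argument of Klaus and Shaw [11]. The limits are the usual WKB formulae, which we prove under our weak smoothness assumptions.

**Lemma 6.1.** *The angles $\phi_\pm$ are real analytic in $\kappa,g>0$, with $\partial_\kappa\phi_\pm<0$ and $\partial_g\phi_\pm>0$. If $\kappa=kg$ and $g\to\infty$, then, locally uniformly in $k\in(0,A_0)$,*
$$\frac{\phi_-+\phi_+}{g}\to\int_{\mathbb R}\sqrt{(A^2-k^2)_+}\,dx,\tag{6.4}$$
$$\frac{\ln R_\pm}{g}\to-2\int_0^k\frac{h\,|x_\pm(h)|}{\sqrt{k^2-h^2}}\,dh,\tag{6.5}$$
$$\partial_\kappa\phi_\pm=O(1).\tag{6.6}$$

*Proof.* It is enough to treat the left half-line. Analyticity follows from the Neumann series. Differentiating (6.1) in the parameters, we find
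$$R_-\partial_g\phi_-=\int_{-\infty}^0AR\,dX>0,\qquad R_-\partial_\kappa\phi_-=-\int_{-\infty}^0R\sin2\phi\,dX.\tag{6.7}$$
Also $(R\sin^2\phi)'+2\kappa R\sin^2\phi=gAR\sin2\phi$. Hence $F(X)=\int_{-\infty}^XAR\sin2\phi\,dY$ is nonnegative, and $F(0)>0$. Where $A=0$ we have $\phi=0$, and elsewhere $1/A=1/A_0+\int_A^{A_0}h^{-2}dh$. By Fubini's theorem,
$$\int_{-\infty}^0R\sin2\phi\,dX=\frac{F(0)}{A_0}+\int_0^{A_0}F(x_-(h))\frac{dh}{h^2}>0.$$

To prove (6.4), note that $\int_0^\pi d\phi/(c-k\sin2\phi)=\pi/\sqrt{c^2-k^2}$ for $c>k$. Consider an interval of length $l$ on which $k\le c_1\le A\le c_2$. By comparison with constant coefficients, the increment of $\phi$ on it lies between $gl\sqrt{c_1^2-k^2}-\pi$ and $gl\sqrt{c_2^2-k^2}+\pi$. Now use (6.2) and Riemann sums on $[x_-(k),0]$.

To prove (6.5), write $g^{-1}\ln R_-=2k\int_{-\infty}^0(\cos2\phi-1)\,dX$. On $X<x_-(k)$, by (6.1) and (6.2), the nonnegative function $A-k\sin2\phi$ has integral at most $\pi/(4g)$, and $1-\cos2\phi\le A^2/k^2$. By dominated convergence we may replace $k\cos2\phi$ there by $\sqrt{k^2-A^2}$.

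On $[x_-(k)+\delta,0]$, with fixed $\delta>0$, the functions $R$ and $\mathcal E$ are comparable, and $0\le(\ln\mathcal E)'\le A'/(A-k)$. Hence
$$C_\delta^{-1}\le R/R_-\le C_\delta\quad\text{on }[x_-(k)+\delta,0].\tag{6.8}$$
So the integral of $\cos2\phi$ over this interval is $O(1/g)$. The remaining interval contributes $O(\delta)$. Thus
$$\frac{\ln R_-}{g}\to2\int_{-\infty}^0\Big(\sqrt{(k^2-A^2)_+}-k\Big)dX=-2\int_{-\infty}^0\int_0^{\min(A,k)}\frac{h\,dh}{\sqrt{k^2-h^2}}\,dX,$$
which is (6.5).

By (6.7), estimate (6.6) follows from $\int_{-\infty}^0R\,dX\le CR_-$. To prove the latter, put $x_1=x_-(k/2)$ and $x_2=x_-(k)/2$. On $[x_2,0]$ use (6.8). On $[x_1,x_2]$ the derivative $A'$ is bounded below, so $\int_{x_1}^{x_2}R\,dX\le C\mathcal E(0)\le C'R_-$. As $R$ increases on $[x_1,x_-(k)]$, this also gives $R(x_1)\le CR_-$. Finally, $R'\ge\kappa R$ on $X\le x_1$ by (6.2), so $\int_{-\infty}^{x_1}R\,dX\le R(x_1)/\kappa$. ∎

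By (6.3), $\alpha(i\kappa)=(R_-R_+)^{1/2}\cos(\phi_-+\phi_+)$. The imaginary eigenvalues $i\kappa_j$ are therefore given by
$$\phi_-+\phi_+=\frac\pi2+j\pi,\qquad gA_0\ge\kappa_0>\kappa_1>\cdots.\tag{6.9}$$
By Lemma 6.1 and the implicit function theorem, each $\kappa_j(g)$ is defined on a half-line $g>g_j$ and is real analytic there.

**Lemma 6.2.** *If $A$ is even, then for each fixed $j$*
$$\kappa_j^2(g)=A_0^2g^2-(2j+1)\omega g+o(g),\qquad g\to\infty.$$

*Proof.* Fix a real $\mu$. Put $\kappa=gA_0-\omega\mu/(2A_0)$ and $X=y/\sqrt{\omega g}$. Define $\varphi$ by
$$\tan\varphi=2A_0\sqrt{g/\omega}\,\tan(\phi-\pi/4),$$
so that $\varphi=\phi-\pi/4$ at multiples of $\pi/2$. Condition (6.9) becomes $\varphi(0)=j\pi/2$. From (6.1), locally uniformly in $y$,
$$\varphi_y=(\mu-y^2)\cos^2\varphi+\sin^2\varphi+o(1).$$
The limit is the Prüfer equation for $-p''+y^2p=\mu p$, with $\tan\varphi=-p'/p$.

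If $L^2>\mu$, then (6.2) gives $-\pi/2<\varphi(-L)<0$ for large $g$. So, up to $o(1)$, $\varphi(0)$ lies between the limiting angles that correspond to the Dirichlet and the Neumann condition at $-L$. These angles increase strictly with $\mu$. They equal $j\pi/2$ at the $j$-th Dirichlet and Neumann eigenvalues on $[-L,L]$, respectively, and both eigenvalues tend to $2j+1$ as $L\to\infty$.

Hence, for large $g$, we have $\varphi(0)<j\pi/2$ if $\mu<2j+1$, and $\varphi(0)>j\pi/2$ if $\mu>2j+1$. By monotonicity in $\kappa$, the value of $\mu$ that corresponds to $\kappa_j$ tends to $2j+1$. ∎

## 7 Maximal focusing of bell-shaped data

In Proposition 3.3 the highest wave appeared when the kernels of $J$ at all the eigenvalues coincided. For even data the time evolution brings these kernels arbitrarily close together. To use this we need an elementary interpolation estimate.

**Lemma 7.1.** *Let $f$ be bounded and holomorphic in $\mathbb C_+$. For finitely many distinct $\kappa_j>0$ put*
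$$\mathcal B(\lambda)=\prod_j\frac{\lambda-i\kappa_j}{\lambda+i\kappa_j},\qquad D=\sum_j\frac{|f(i\kappa_j)|}{\kappa_j|\mathcal B'(i\kappa_j)|}.$$
*Then $|f|\le(\|f\|_\infty+D)|\mathcal B|+D$ in $\mathbb C_+$.*

*Proof.* The function
$$f_0(\lambda)=\sum_j\frac{f(i\kappa_j)\,\mathcal B(\lambda)}{\mathcal B'(i\kappa_j)(\lambda-i\kappa_j)}$$
is bounded by $D$, and $f-f_0$ is divisible by $\mathcal B$. ∎

**Theorem 7.2.** *Let $A$ be bell-shaped, and let $\psi^\varepsilon$ be the solution of (1.2) with $\psi^\varepsilon(x,0)=A(x)$.*

(i) *Suppose that $A$ is even. Then there is a countable set $\mathcal Z$, and for each $\varepsilon\notin\mathcal Z$ an unbounded set $\mathcal T_\varepsilon$ of positive times, such that for any choice of $t_\varepsilon\in\mathcal T_\varepsilon$*
$$\varepsilon\psi^\varepsilon(0,t_\varepsilon)\to\frac M2\qquad\text{as }\varepsilon\to0,\ \varepsilon\notin\mathcal Z.$$
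*Consequently $\varepsilon\sup_{x,t}|\psi^\varepsilon|\to M/2$ along these $\varepsilon$, and (5.3) holds at the points $(0,t_\varepsilon)$.*

(ii) *If $A$ is not even, then $\limsup_{\varepsilon\to0}\varepsilon\sup_{x,t}|\psi^\varepsilon|<M/2$.*

*Proof.* Let $J$ be the Jost matrix of the solution of (1.3) with datum $gA$, and put $\ell=8/(g^2M)$. The solution of mass 8 centred at a point $(X,T)$, as in the proof of Theorem 5.1, has at the origin the Jost matrix $J(X,T,\lambda/\ell)$.

(i) Let $(n_j)$ be a finite sequence of integers with $\sum jn_j\ne0$. Then $\sum n_j$ and $\sum(2j+1)n_j$ do not both vanish. By Lemma 6.2 the analytic function $\sum n_j\kappa_j^2(g)$ is not identically zero on its half-line of definition, so it has countably many zeros. Let $\mathcal Z$ consist of the reciprocals of all these zeros, for all such sequences.

Fix $\varepsilon\notin\mathcal Z$, and consider the finitely many $\kappa_j$ that exceed 1. Every integer relation $\sum n_j\kappa_j^2=0$ among them satisfies $\sum jn_j=0$. By Kronecker's theorem there are arbitrarily large $T$ for which all the numbers
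$$c_j(T)=(-1)^je^{2i\kappa_j^2T}$$
are as close to 1 as we please.

Since $A$ is even, $\phi_\pm=\pi/4+j\pi/2$ and $R_-=R_+$ at $\kappa_j$. By (6.3), $J(0,0,i\kappa_j)$ annihilates $((-1)^j,1)^{\mathrm T}$. By (2.7), $J(0,T,i\kappa_j)$ annihilates $(c_j(T),1)^{\mathrm T}$. Thus $f=v^*J(0,T,\cdot)v$ satisfies $|f(i\kappa_j)|\le|c_j(T)-1|$.

The product $\mathcal B$ of Lemma 7.1 does not depend on $T$. So the set of $T>0$ for which $D\le\varepsilon$ is unbounded. Let $\mathcal T_\varepsilon$ be the corresponding set of times $t=T/\varepsilon$. At these times
$$|f|\le(\sqrt2+\varepsilon)|\mathcal B|+\varepsilon.\tag{7.1}$$

Now let $\varepsilon\to0$. Let $n_g(k)$ be the number of our $\kappa_j$ that exceed $kg$. By (6.4), (6.9) and Fatou's lemma,
$$\liminf\frac1{g^2}\sum_j\kappa_j=\liminf\int_0^{A_0}\frac{n_g(k)}{g}\,dk\ge\frac1\pi\int_{\mathbb R}\int_0^{A}\sqrt{A^2-k^2}\,dk\,dx=\frac M4.$$
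So $\liminf\ell\sum\kappa_j\ge2$, while $\ell\kappa_0\to0$. For fixed $\lambda\in\mathbb C_+$ this gives
$$\limsup|\mathcal B(\lambda/\ell)|\le e^{-4\operatorname{Im}\lambda/|\lambda|^2}=|e^{-4i/\lambda}|.$$

Let $\Theta\in\mathcal I$ be any limit point of $J(0,\varepsilon t_\varepsilon,\lambda/\ell)$. By (7.1) the function $e^{4i/\lambda}v^*\Theta v$ is bounded in $\mathbb C_+$. Its modulus is at most 1 on $\mathbb R\setminus\{0\}$, hence in all of $\mathbb C_+$. Expansion at $i\infty$ gives
$$4+\operatorname{Re}H[\Theta]_{12}=v^*H[\Theta]v\ge8.$$
By Lemma 4.3, $H[\Theta]_{12}=4$. Lemma 4.1 now shows that $8\varepsilon M^{-1}\psi^\varepsilon(0,t_\varepsilon)\to4$, and Theorem 5.1 gives the rest.

(ii) Suppose the contrary. By (5.2) and (5.4) there are a sequence $g\to\infty$ and points $(X_g,T_g)$ at which, for every fixed $\gamma>0$, the diagonal entries of $J$ satisfy
$$m_1^-(i\gamma/\ell),\ m_2^+(i\gamma/\ell)\ \longrightarrow\ \frac{1+e^{-4/\gamma}}2>\frac12.\tag{7.2}$$
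A constant phase factor in $q$ does not affect these entries.

At an eigenvalue $i\kappa_j=ik_jg$, formulae (2.7), (6.3) and (6.5) give, at $(X_g,T_g)$,
$$\frac{|m^-|}{|m^+|}=e^{-2\kappa_jX_g}\Big(\frac{R_-}{R_+}\Big)^{1/2}=e^{g(\zeta(k_j)-2k_jX_g+o(1))},\qquad\zeta(k)=\int_0^k\frac{h\,(x_+(h)+x_-(h))}{\sqrt{k^2-h^2}}\,dh.$$
This holds uniformly for $k_j$ in compact subsets of $(0,A_0)$.

If $\zeta(k)/k$ were constant, then $x_++x_-$ would be constant, by the injectivity of the Abel transform. Letting $h\to A_0$ we would get $x_+=-x_-$, so $A$ would be even. Hence $\zeta(k)/k$ takes two different values, and $2X_g$ cannot be close to both.

Recall that $|m^\pm|\le1$. Passing to a subsequence, we find a closed interval $\Delta\subset(0,A_0)$ and $c>0$ such that one of the functions $f=m_1^-$, $f=m_2^+$ satisfies
$$|f(i\kappa_j)|\le e^{-cg}\qquad\text{for all }\kappa_j\in g\Delta.$$
By (6.4) the number of these $\kappa_j$ is at least a constant times $g$. By (6.6) their mutual distances are at least some $c_1>0$.

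Choose $n=[\delta g]$ of them, with small $\delta>0$, and form $\mathcal B$ from these. Using $p!\,(n-1-p)!\ge2^{1-n}(n-1)!$, we get for large $g$
$$2\kappa_j|\mathcal B'(i\kappa_j)|=\prod_{l\ne j}\frac{|\kappa_j-\kappa_l|}{\kappa_j+\kappa_l}\ge\Big(\frac{c_1}{4A_0g}\Big)^{n-1}(n-1)!\ge(c_2\delta)^{\delta g},$$
with $c_2$ independent of $\delta$. Fix $\delta$ so small that $(c_2\delta)^{-\delta}<e^{c}$. Then $D\to0$.

On the other hand, the chosen eigenvalues satisfy $\ell\sum\kappa_j\ge c_3>0$, so $|\mathcal B(i\gamma/\ell)|\le e^{-2c_3/\gamma}$ for large $g$. Lemma 7.1 yields $\limsup|f(i\gamma/\ell)|\le e^{-2c_3/\gamma}$. For small $\gamma$ this contradicts (7.2). ∎

In one case the focusing time is explicit.

**Proposition 7.3.** *Let $q$ be the solution of (1.3) with $q(X,0)=g\operatorname{sech}X$, where $g=N+\frac12$ and $N$ is a positive integer. Then*
$$g^2-\tfrac34\le|q(0,\pi/2)|\le\sup_{X,T}|q|\le g^2+\tfrac14.$$
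*Thus for $A=\operatorname{sech}x$ and $\varepsilon=1/(N+\frac12)$, the limit (5.3) holds at $x_\varepsilon=0$, $t_\varepsilon=\pi/(2\varepsilon)$.*

*Proof.* The mass of $q$ is $2g^2$. By Satsuma and Yajima [14], $\kappa_j=N-j$ for $0\le j<N$, and $\beta=\operatorname{sech}\pi\lambda$. Since $\int_{\mathbb R}\ln(1+\operatorname{sech}y)\,dy=\pi^2/4$, we have $B=1/4$. The upper bound is therefore (3.1).

At $T=\pi/2$ every $c_j$ equals $(-1)^N$. Apply Lemma 3.1 to $e^*Je$, with $e=((-1)^N,1)^{\mathrm T}/\sqrt2$ and $W=1+\beta$. It gives
$$g^2+|q(0,\pi/2)|\ge e^*He\ge2N(N+1)-\tfrac14=2g^2-\tfrac34.$$
The last assertion follows from Theorem 5.1. ∎

## 8 The function $\Psi(0,T)$

The reduction of $\Psi(0,T)$ to dP3 is due to Suleimanov [15], see also [10]. We derive it in order to fix the constants that go with (5.3).

**Proposition 8.1.** *Let $u$ be the odd meromorphic solution of (1.1) with $a=i/2$, $b=4$ and $u(0)=0$. For $\tau>0$,*
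$$\Psi(0,\tau^2)=\frac{u(\tau)}{i\tau}\exp\Big(2i\int_0^\tau|u(y)|^2\frac{dy}{y}\Big),\qquad u'=4i-\frac{2i}{\tau}|u|^2u.\tag{8.1}$$

*Proof.* By [5, Section 1.2], at $X=0$ the matrix $\mathbf W=\mathbf Pe^{-i(\theta+2/\lambda)\sigma_3}$ satisfies $\mathbf W_T=V\mathbf W$ and $\mathbf W_\lambda=\mathcal L\mathbf W$. Here $V$ is as in (2.2) with $q=\Psi$, and
$$\mathcal L=\frac{2T}{\lambda}V+\frac{2i}{\lambda^2}\mathbf N(T),\qquad\mathbf N(0)=G^{-1}\sigma_3G=\sigma_1.$$
Since $\Psi$ is even, $\Psi_X(0,T)=0$. In the $(1,2)$ entry of $\mathcal L_T-V_\lambda+[\mathcal L,V]=0$, the coefficients of $\lambda^{-2}$ and $\lambda^0$ give
$$\mathbf N_{12}'=i|\Psi|^2\mathbf N_{12},\qquad\Psi+2T\Psi_T=4\mathbf N_{12}.$$

Define $u(\tau)=i\tau\Psi(0,\tau^2)/\mathbf N_{12}(\tau^2)$. The two equations then become (8.1). The second equation (8.1) implies $(|u|^2)'=8\operatorname{Im}u$ and $\tau u'/u=4i\tau/u-2i|u|^2$. Hence
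$$\Big(\frac{\tau u'}{u}\Big)'=\frac{4i}{u}+\Big(\frac{16\tau}{u^2}-8\bar u\Big)-8(u-\bar u)=-8u+\frac{4i}{u}+\frac{16\tau}{u^2}.$$
This is (1.1) with $a=i/2$ and $b=4$. The function $u$ is odd and holomorphic at the origin, so by [10, Theorem 2.7] it is the solution in the statement. ∎

**Corollary 8.2.** *For $a=\pm i/2$ and $b>0$, the odd meromorphic solution of (1.1) vanishing at the origin satisfies $\operatorname{Re}u(\tau)>0$ and $|u(\tau)|\le b\tau$ for all $\tau>0$.*

*Proof.* By scaling and complex conjugation it suffices to take $a=i/2$ and $b=4$. From (8.1),
$$\operatorname{Re}u'=\frac2\tau|u|^2\operatorname{Im}u=\frac{(|u|^4)'}{8\tau}.$$
Integration by parts gives
$$\operatorname{Re}u(\tau)=\frac{|u(\tau)|^4}{8\tau}+\int_0^\tau\frac{|u(y)|^4}{8y^2}\,dy>0.$$
The second inequality says that $|\Psi(0,T)|\le4$, which follows from Theorem 4.2 and Lemmas 4.3 and 4.4. ∎
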